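\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Hs}{\mathcal{H}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\XX}{\mathcal{X}}
\newcommand{\VV}{\mathcal{V}}
\newcommand{\Sn}{\mathbb{S}^{n-1}}
\newtheorem{definition}{Definition}[section]
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{remark}[definition]{Remark}

\begin{document}

\title{Hilbert's third problem with cuts of finite area}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that two polytopes of equal volume in $\R^n$ can always be dissected into one another with finitely many open pieces whose boundaries have finite $(n-1)$-dimensional measure. We also determine when translations suffice. The pieces are polyhedral away from finitely many segments. They cannot in general be taken polyhedral away from finitely many points or, in $\R^3$, semialgebraic.
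\end{abstract}

\maketitle

{\small
\noindent{\bf Keywords}: Hilbert's third problem, equidecompositions, Dehn invariant, Hadwiger functionals, sets of finite perimeter, Pisot units.

\vspace{6pt}\noindent{\it 2020 Mathematics Subject Classification:} 52B45, 28A75, 49Q15, 11R06.}

\section{Introduction}

By the theorem of Wallace, Bolyai, and Gerwien, a polygon can be cut into finitely many polygons which reassemble into any other polygon of the same area. Hilbert's third problem asks whether polyhedra in $\R^3$ behave in the same way. Dehn \cite{Dehn} showed that they do not. The quantity
\begin{equation}\label{dehn}
\sum_{e}\ell(e)\otimes\alpha(e)\in\R\otimes_\Z(\R/\pi\Z),
\end{equation}
where $\ell(e)$ and $\alpha(e)$ are the length and the dihedral angle of an edge $e$, is preserved by polyhedral dissections. It vanishes for a cube but not for a regular tetrahedron. By a theorem of Sydler \cite{Syd}, volume and \eqref{dehn} are the only obstructions.

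It is then natural to ask how irregular the pieces have to be for Dehn's obstruction to disappear. Laczkovich \cite{Lac} proved that two bounded sets in $\R^n$ of equal positive volume, with boundaries of upper Minkowski dimension less than $n$, are equidecomposable by translations; his pieces need not be measurable. Wagon \cite[Question 3.14]{Wag} had asked whether a regular tetrahedron and a cube are equidecomposable with measurable pieces, and Grabowski, M\'ath\'e, and Pikhurko \cite{GMP17,GMP22} proved that they are. Marks and Unger \cite{MU} obtained Borel pieces. M\'ath\'e, Noel, and Pikhurko \cite{MNP} obtained pieces whose boundaries have upper Minkowski dimension at most $n-\zeta$, for a small $\zeta>0$; see also \cite{UVW} for the Borel complexity of the pieces. To our knowledge, the bound $3-\zeta$ of \cite{MNP} is the best available one on the size of the cuts which turn a tetrahedron into a cube.

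We address the end point of this line of problems: \emph{can the cuts have finite area?} We have not seen the question stated in this form, but it marks the limit of what can be asked about the size of the cuts, since the boundary of a nonempty bounded open set has positive $\Hs^{n-1}$-measure. Dissections of finite area are also the ones produced by the piecewise-rigid maps of fracture mechanics \cite{CGP}. No theorem as general as those above can give them, because with pieces of finite perimeter a ball cannot be turned into a cube (cf.\ Remark \ref{r:ball}).

In Theorem \ref{t:main} we show that for polytopes the answer is positive in every dimension. Namely, if $P,Q\subset\R^n$ are polytopes of equal volume, there are disjoint open sets $E_1,\dots,E_p\subset P$ and orientation-preserving isometries $g_1,\dots,g_p$ such that the sets $g_jE_j$ are disjoint and
\begin{equation}\label{intro:main}
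P=\bigcup_{j=1}^p\overline{E_j},\qquad Q=\bigcup_{j=1}^p g_j\overline{E_j},\qquad \sum_{j=1}^p\Hs^{n-1}(\partial E_j)<+\infty .
\end{equation}
The boundaries $\partial E_j$ have finite upper Minkowski content, hence Minkowski dimension exactly $n-1$, and they are locally polyhedral outside finitely many segments. One may also choose all the $g_j$ of the form $x\mapsto\pm x+a$. Translations alone suffice if and only if $h_\nu(P)=h_\nu(Q)$ for every unit vector $\nu$, where
\begin{equation}\label{intro:h}
h_\nu(P):=\Hs^{n-1}(\{\nu_P=\nu\})-\Hs^{n-1}(\{\nu_P=-\nu\})
\end{equation}
and $\nu_P$ is the outer normal to $\partial P$. For polygons and polygonal pieces the last two statements are the theorems of Hadwiger and Glur \cite{HG}. For $n\geq3$ they fail with polytopal pieces, owing to invariants carried by the faces of codimension at least two. Our result says that cuts of finite area remove exactly these invariants.

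As in \cite{MU}, we first construct a bounded integer-valued flow. That is, we write $\chi_P-\chi_Q$ as a finite sum of functions $w-w(\cdot-v)$, with $w$ bounded and integer-valued; a cancellation argument of Zylev \cite{Zyl} then gives the dissection. Our flow is explicit, and uses neither discrepancy estimates nor rounding. Its starting point is the behaviour of the Hadwiger functionals under dilations \cite{Had}. By the theorem of Jessen and Thorup \cite{JT} and Sah \cite{Sah}, if the volumes and the quantities \eqref{intro:h} agree, a polyhedral dissection reduces the problem to about $r^{-(n-2)}$ similar problems of size $r$. Iterating this reduction, as in Euclid's exhaustion of a tetrahedron by prisms, produces cuts of finite area, but it requires infinitely many different translations.

To reduce these to finitely many, we take the scales $r$ to be powers of a cubic Pisot unit. A translation needed at scale $r$ is then a sum of about $r^{-1/2}$ vectors from a fixed finite set. Each step costs an area $r^{n-1}$, so scale $r$ contributes about
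\[
r^{-(n-2)}\cdot r^{-1/2}\cdot r^{n-1}=r^{1/2},
\]
which is summable. It remains to keep the flow bounded. We place the small polytopes so that they travel in tubes of bounded overlap, while the integrality of the field norm keeps their successive positions in each tube apart.

In Section \ref{s:sharp} we show that Dehn's obstruction survives for two more regular classes of pieces. In Theorem \ref{t:points} we prove that pieces which are polyhedral away from finitely many points are no more useful than polytopes, and in Theorem \ref{t:semi} we prove the same for semialgebraic pieces in $\R^3$. We do not know whether the pieces in \eqref{intro:main} can be Lipschitz domains.

\section{Notation and preliminaries}

\subsection{Notation}
Throughout, $n\geq3$. We write $|E|$ for the Lebesgue measure of $E\subset\R^n$, $B_\delta$ for the closed ball of radius $\delta$ centred at $0$, $e_1,\dots,e_n$ for the canonical basis, and $\pi_i$ for the orthogonal projection onto $e_i^\perp$. Unless otherwise stated, sets and functions which agree almost everywhere are identified. For $BV$ functions and sets of finite perimeter see \cite{AFP}.

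For an isometry $g$, a vector $a$, and $s>0$ we set
\[
gf:=f\circ g^{-1},\qquad \tau_af:=f(\cdot-a),\qquad D_sf:=f(\cdot/s).
\]
A \emph{polytope} is a nonempty finite union of $n$-simplices, and $\PP$ is the group of finite integer combinations of characteristic functions of polytopes. A function is \emph{polyhedral near $x$} if it agrees with an element of $\PP$ in a neighbourhood of $x$. By compactness, a compactly supported function which is polyhedral near every point belongs to $\PP$.

\subsection{Admissible sets}
Let $S(f)$ be the closed set of points having no neighbourhood in which $f$ is a.e.\ constant.

\begin{definition}\label{d:adm}
A bounded, compactly supported, measurable function $f\colon\R^n\to\Z$ is called admissible if
\begin{itemize}
\item[(a)] there is $C>0$ such that $|S(f)+B_\delta|\leq C\delta$ for every $\delta\in(0,1)$;
\item[(b)] $f$ is polyhedral near every point outside a finite union of segments.
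\end{itemize}
A set is called admissible if its characteristic function is.
\end{definition}

Admissible functions form a ring which contains $\PP$ and is invariant under isometries. Their level sets $\{f=c\}$, $c\neq0$, are admissible. An admissible set $E$ agrees a.e.\ with the open set of points near which $\chi_E=1$ a.e., and the topological boundary of this open set lies in $S(\chi_E)$. By (a) this boundary has finite $\Hs^{n-1}$-measure. In particular, $E$ is Jordan measurable and has finite perimeter \cite[Proposition 3.62]{AFP}.

Given a group $G$ of isometries, we say that $A$ and $B$ are \emph{$G$-equidecomposable} with pieces in a given class if there are finitely many sets $E_j$ in that class and $g_j\in G$ such that $\chi_A=\sum_j\chi_{E_j}$ and $\chi_B=\sum_jg_j\chi_{E_j}$. If $A$ and $B$ are polytopes and the pieces are admissible, their open representatives satisfy \eqref{intro:main}.

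The following version of Zylev's theorem \cite{Zyl} is proven in Appendix \ref{a:zylev}.

\begin{lemma}\label{l:zylev}
Let $G$ be a group of isometries containing all translations, and let $P,Q$ be polytopes. Assume that
\begin{equation}\label{cobd}
\chi_P-\chi_Q=\sum_{j=1}^p(w_j-g_jw_j),\qquad g_j\in G.
\end{equation}
If the functions $w_j$ are admissible, then $P$ and $Q$ are $G$-equidecomposable with admissible pieces. If they belong to $\PP$, the pieces can be taken to be polytopes.
\end{lemma}

\subsection{Hadwiger functionals}
A \emph{flag of rank} $r\in\{1,\dots,n\}$ is a chain $\Phi$ of linear subspaces $V_r\subset\dots\subset V_n=\R^n$, with $\dim V_j=j$, together with a choice of a positive side of each $V_j$ in $V_{j+1}$. A convex polytope $K$ has at most finitely many chains of faces $F_r\subset\dots\subset F_n=K$ with the affine hull of each $F_j$ a translate of $V_j$. One sets
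\[
H_\Phi(K):=\sum\varepsilon_r\cdots\varepsilon_{n-1}\,\Hs^r(F_r),
\]
where the sum runs over these chains, and $\varepsilon_j=\pm1$ according as $F_{j+1}$ lies on the positive or on the negative side of $F_j$. Each $H_\Phi$ extends to a translation-invariant homomorphism $\PP\to\R$, and
\begin{equation}\label{homog}
H_\Phi(D_sf)=s^rH_\Phi(f)\qquad\text{for }s>0.
\end{equation}
The functional of rank $n$ is the integral, and those of rank $n-1$ are the functionals $h_\nu$ in \eqref{intro:h}.

We need the following theorem of Jessen and Thorup \cite{JT} and Sah \cite{Sah}; see \cite[Section 1]{LL} for this formulation.

\begin{theorem}\label{t:JTS}
Two polytopes $P,Q$ are equidecomposable by translations with polytopal pieces if and only if $H_\Phi(P)=H_\Phi(Q)$ for all flags $\Phi$ of rank $1,\dots,n$.
\end{theorem}

Consequently, if $f\in\PP$ is annihilated by every $H_\Phi$, then $f$ is a finite sum of functions of the form
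\begin{equation}\label{elem}
\chi_E-\tau_{te_i}\chi_E,\qquad E\text{ a polytope},\quad t\in\R\setminus\{0\},\quad i\in\{1,\dots,n\}.
\end{equation}
Indeed, write $f=\sum_j\chi_{P_j}-\sum_l\chi_{Q_l}$, translate the $P_j$ apart from one another and likewise the $Q_l$, and apply Theorem \ref{t:JTS} to the two unions. Then split every translation which has been used into its coordinate components.

\subsection{A cubic unit}
Let $\varrho>1$ be the real root of the irreducible polynomial $X^3-X-1$, let $\Gamma:=\Z[\varrho]$, and let $\sigma\colon\Gamma\to\C$ be one of the two non-real embeddings. The product of the three roots is $1$, so that
\[
\varrho^{-1}\in\Gamma\qquad\text{and}\qquad|\sigma\varrho|=\varrho^{-1/2}.
\]
The map $\gamma\mapsto(\gamma,\sigma\gamma)$ identifies $\Gamma$ with a lattice in $\R\times\C$, as in the theory of model sets \cite{Mey}. Since the norm of a nonzero algebraic integer is a nonzero integer,
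\begin{equation}\label{norm}
|\gamma|\,|\sigma\gamma|^2\geq1\qquad\text{for every }\gamma\in\Gamma\setminus\{0\}.
\end{equation}

\begin{lemma}\label{l:arith}
There is a constant $C_0>0$ with the following properties.
\begin{itemize}
\item[(i)] For every $z\in\R$ and every integer $j\geq0$ there is $\gamma\in\Gamma$ such that $|\gamma-z|\leq C_0\varrho^{-j}$ and $|\sigma\gamma|\leq C_0\varrho^{j/2}$.
\item[(ii)] For every $\gamma\in\Gamma$ there are $\gamma_0=0,\gamma_1,\dots,\gamma_L=\gamma$ in $\Gamma$, with $L\leq C_0(|\gamma|+|\sigma\gamma|)$ and $\gamma_l-\gamma_{l-1}\in\{\pm1,\pm\varrho,\pm\varrho^2\}$, such that
\[
|\gamma_l|\leq|\gamma|+C_0\qquad\text{and}\qquad|\gamma_l-\gamma_j|\geq(2|\sigma\gamma|+2C_0)^{-2}\quad\text{for }l\neq j.
\]
\end{itemize}
\end{lemma}

\begin{proof}
For (i), take a lattice point at bounded distance from $(\varrho^jz,0)$ and multiply the corresponding element of $\Gamma$ by $\varrho^{-j}$.

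For (ii), write $\gamma=m_0+m_1\varrho+m_2\varrho^2$ with $m\in\Z^3$. Join $0$ to $m$ by a nearest-neighbour path in $\Z^3$ which is monotone in each coordinate and stays at bounded distance from the segment $[0,m]$. Its length is $|m_0|+|m_1|+|m_2|\leq C_0(|\gamma|+|\sigma\gamma|)$. The corresponding elements $\gamma_l$ are distinct and satisfy $|\gamma_l|\leq|\gamma|+C_0$ and $|\sigma\gamma_l|\leq|\sigma\gamma|+C_0$. Their separation follows from \eqref{norm}.
\end{proof}

\section{Setting of the problem and main result}\label{s:main}

We study the functions $f\in\PP$ such that
\begin{equation}\label{hyp}
\int_{\R^n}f\,dx=0\qquad\text{and}\qquad h_\nu(f)=0\quad\text{for every }\nu\in\Sn .
\end{equation}
We first show that, up to a polyhedral dissection, such a function is a sum of a controlled number of small copies of functions from a finite family.

\begin{proposition}[Self-similarity]\label{p:self}
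Let $f\in\PP$ satisfy \eqref{hyp}. There exist integers $m\geq1$ and $M\geq2$ and a finite set $\XX\subset\PP$ containing $f$ with the following properties. The numbers $\lambda:=\varrho^{-m}$ and $N:=M^{n-1}$ satisfy
\begin{equation}\label{count}
N\leq\lambda^{-(n-2)-\frac1{2n}},
\end{equation}
and for every $\xi\in\XX$ there are $\xi^\eta\in\XX$, indexed by $\eta\in\{0,\dots,M-1\}^{n-1}$, such that
\begin{equation}\label{rem}
R_\xi:=\xi-\sum_\eta D_\lambda\xi^\eta
\end{equation}
is a finite sum of functions of the form \eqref{elem}.
\end{proposition}

\begin{proof}
The polynomial
\[
q(X):=\prod_{r=1}^{n-2}(X-\varrho^r)(X-\sigma\varrho^r)(X-\overline{\sigma\varrho^r})
\]
is monic of degree $d=3(n-2)$ and has integer coefficients. Let $A$ be the integer matrix defined by $X^{1+a}\equiv\sum_{b=0}^{d-1}A_{ab}X^b$ modulo $q$, for $0\leq a<d$. Then
\begin{equation}\label{power}
X^{m+a}\equiv\sum_b(A^m)_{ab}X^b\pmod q\qquad\text{for every }m\geq1.
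\end{equation}
The eigenvalues of $A$ are the roots of $q$, so its spectral radius is $\varrho^{n-2}$. Set $\omega:=\varrho^{n-2+\frac1{4n}}$. For $m$ large we have
\[
\max_a\sum_b|(A^m)_{ab}|\leq\omega^m\qquad\text{and}\qquad 2^{n-1}\leq\varrho^{\frac m{4n}}.
\]
Fix such an $m$ and let $M:=\lceil\omega^{m/(n-1)}\rceil$. Then $M\geq2$ and $\omega^m\leq N\leq2^{n-1}\omega^m$, which gives \eqref{count}.

Let $f_a:=D_{\varrho^a}f$ and $\XX:=\{0,\pm f_0,\dots,\pm f_{d-1}\}$. We claim that for every flag $\Phi$
\begin{equation}\label{same}
H_\Phi(f_a)=H_\Phi\Big(\sum_b(A^m)_{ab}D_\lambda f_b\Big).
\end{equation}
If the rank $r$ of $\Phi$ is $n-1$ or $n$, both sides vanish by \eqref{hyp}. If $r\leq n-2$, then $q(\varrho^r)=0$, and \eqref{power} gives $\varrho^{ra}=\sum_b(A^m)_{ab}\varrho^{r(b-m)}$. Hence \eqref{same} follows from \eqref{homog}.

Since $\sum_b|(A^m)_{ab}|\leq N$ and $0\in\XX$, the sum in \eqref{same} can be written as a sum of exactly $N$ functions in $D_\lambda\XX$. Theorem \ref{t:JTS} now gives the conclusion for $\xi=f_a$. The case $\xi=-f_a$ follows by changing signs, and the case $\xi=0$ is trivial.
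\end{proof}

The core of the proof is to iterate Proposition \ref{p:self} using only finitely many translations.

\begin{proposition}[Bounded flows of finite area]\label{p:flow}
Let $f\in\PP$ satisfy \eqref{hyp}. There exist a finite set $\VV\subset\R^n$ and admissible functions $w_v$, $v\in\VV$, such that
\[
f=\sum_{v\in\VV}(w_v-\tau_vw_v).
\]
\end{proposition}

\begin{proof}
We fix the data provided by Proposition \ref{p:self}, together with a representation of each $R_\xi$ as a sum of functions \eqref{elem}. Below, $C$ and $c$ are positive constants which depend only on these data. Set $\theta:=M\lambda$. By \eqref{count} we have $\theta^{n-1}=N\lambda^{n-1}<1$, so that $2\lambda\leq\theta<1$. The proof has four steps.

\medskip
\noindent\emph{Step 1: Positions.}
For $k\geq0$ let $I_k:=\{0,\dots,M^k-1\}^{n-1}$; this set has $N^k$ elements. Every element of $I_{k+1}$ can be written in exactly one way as $M\mu+\eta$, with $\mu\in I_k$ and $\eta\in I_1$. We define $\xi_{k,\mu}\in\XX$ recursively by
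\[
\xi_{0,0}:=f,\qquad\xi_{k+1,M\mu+\eta}:=(\xi_{k,\mu})^\eta .
\]
Consider the linear map
\[
\kappa\colon\Z^{n-1}\to\Z^n,\qquad\kappa(\mu):=(\mu_1,\dots,\mu_{n-1},\mu_1+\dots+\mu_{n-1}),
\]
and note that $\pi_i\circ\kappa$ is injective for every $i$. For $\mu\in I_k$ set
\[
z_{k,\mu}:=\theta^k(1,\dots,1)+\lambda^k\kappa(\mu).
\]
Then
\begin{equation}\label{z}
z_{k,\mu}\in[\theta^k,n\theta^k]^n\qquad\text{and}\qquad z_{k+1,M\mu+\eta}=\theta z_{k,\mu}+\lambda^{k+1}\kappa(\eta).
\end{equation}
For $1\leq j\leq n$ let $\Lambda_j$ be the diagonal matrix whose first $j-1$ entries equal $\theta$ and whose other entries equal $1$. For all $i,j$ we have
\begin{align}
\theta^{k+1}\leq|\pi_i\Lambda_jz_{k,\mu}|&\leq C\theta^k,\label{annulus}\\
|\pi_i\Lambda_jz_{k,\mu}-\pi_i\Lambda_jz_{k,\mu'}|&\geq\theta\lambda^k\qquad\text{if }\mu\neq\mu'.\label{sep}
\end{align}
Finally, Lemma \ref{l:arith}(i), applied to each coordinate with $j=mk$, gives $b_{k,\mu}\in\Gamma^n$ such that
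\begin{equation}\label{b}
|b_{k,\mu}-z_{k,\mu}|\leq C\lambda^k\qquad\text{and}\qquad|\sigma b_{k,\mu}|\leq C\lambda^{-k/2}.
\end{equation}

\medskip
\noindent\emph{Step 2: Construction of the flow.}
Set
\[
F_k:=\sum_{\mu\in I_k}\tau_{b_{k,\mu}}D_{\lambda^k}\xi_{k,\mu}.
\]
Since $\|F_k\|_{L^1}\leq C(N\lambda^n)^k\to0$, we have $F_0=\sum_{k\geq0}(F_k-F_{k+1})$ in $L^1$. By \eqref{rem},
\begin{equation}\label{tele}
F_k-F_{k+1}=\sum_{\mu\in I_k}\Big(\tau_{b_{k,\mu}}D_{\lambda^k}R_{\xi_{k,\mu}}+\sum_{\eta\in I_1}\big(\tau_{b_{k,\mu}}-\tau_{b_{k+1,M\mu+\eta}}\big)D_{\lambda^{k+1}}(\xi_{k,\mu})^\eta\Big).
\end{equation}
We claim that the term with index $\mu$ in \eqref{tele} is a sum of at most $C$ functions of the form
\begin{equation}\label{move}
(\tau_y-\tau_{y+t\gamma e_i})D_{\lambda^k}\varphi,
\end{equation}
which we call the \emph{moves} of $(k,\mu)$ in direction $i$. Here $\varphi$ and $t$ belong to fixed finite subsets of $\PP$ and $\R\setminus\{0\}$, respectively, and
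\begin{equation}\label{moveprop}
\gamma\in\Gamma,\qquad|\gamma|\leq C,\qquad|\sigma\gamma|\leq C\lambda^{-k/2},\qquad|y-\Lambda_jz_{k,\mu}|\leq C\lambda^k\ \text{ for some }j.
\end{equation}
Indeed, each summand \eqref{elem} of $R_{\xi_{k,\mu}}$ gives a move with $\varphi=\chi_E$, $y=b_{k,\mu}$, $\gamma=\lambda^k$, and $j=1$. For the other terms, write $b=b_{k,\mu}$ and $b'=b_{k+1,M\mu+\eta}$, and pass from $b$ to $b'$ one coordinate at a time. The $i$-th change is a move with
\[
\varphi=D_\lambda(\xi_{k,\mu})^\eta,\qquad y=(b'_1,\dots,b'_{i-1},b_i,\dots,b_n),\qquad t=1,\qquad\gamma=b'_i-b_i .
\]
By \eqref{z} and \eqref{b}, it satisfies \eqref{moveprop} with $j=i$. This proves the claim.

For each move we apply Lemma \ref{l:arith}(ii) to $\gamma$ and rewrite \eqref{move} as
\[
\sum_{l=1}^L(\beta_l-\tau_{v_l}\beta_l),\qquad\beta_l:=\tau_{y+t\gamma_{l-1}e_i}D_{\lambda^k}\varphi,\qquad v_l:=t(\gamma_l-\gamma_{l-1})e_i .
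\]
All the vectors $v_l$ belong to one finite set $\VV$, consisting of vectors $\pm t\varrho^ae_i$ with $a\in\{0,1,2\}$. We call $\beta_l$ a \emph{block} of level $k$, with \emph{centre} $y+t\gamma_{l-1}e_i$ and \emph{step} $v_l$. Blocks of level $k$ have the following properties:
\begin{itemize}
\item[(B1)] each is bounded by $C$ and vanishes outside the ball of radius $C\lambda^k$ about its centre, and all centres lie in $B_C$;
\item[(B2)] the centres of the blocks of one move lie on the line $y+\R e_i$, at mutual distance at least $c\lambda^k$;
\item[(B3)] there are at most $C(N\lambda^{-1/2})^k$ of them.
\end{itemize}
Let $w_v$ be the sum of all blocks with step $v$. By \eqref{count},
\begin{equation}\label{summable}
N\lambda^{-1/2}\lambda^{n-1}\leq\lambda^{\frac12-\frac1{2n}}<1.
\end{equation}
Hence (B1) and (B3) show that these sums converge absolutely in $L^1$, and
\[
\tau_{b_{0,0}}f=F_0=\sum_{v\in\VV}(w_v-\tau_vw_v).
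\]
Translating by $-b_{0,0}$ gives the desired identity. It remains to prove that each $w_v$ is admissible.

\medskip
\noindent\emph{Step 3: Boundedness.}
Fix $x\in\R^n$. We show that at most $C$ blocks are nonzero at $x$. If a block of a move of $(k,\mu)$ in direction $i$ is nonzero at $x$, then by (B1), (B2), and \eqref{moveprop} we have, for some $j$,
\begin{equation}\label{tube}
|\pi_ix-\pi_i\Lambda_jz_{k,\mu}|\leq C\lambda^k .
\end{equation}
There are $n^2$ pairs $(i,j)$, so we may fix one of them. Since $\lambda^k\leq2^{-k}\theta^k$, for all $k$ larger than a constant \eqref{annulus} and \eqref{tube} give
\[
\tfrac12\theta^{k+1}\leq|\pi_ix|\leq C\theta^k .
\]
Thus at most $C$ values of $k$ can occur. For each $k$, by \eqref{sep} at most $C$ indices $\mu$ satisfy \eqref{tube}. Each pair $(k,\mu)$ has at most $C$ moves. Finally, by (B1) and (B2) at most $C$ blocks of a given move are nonzero at $x$. Therefore $w_v$ is bounded, integer-valued, and compactly supported.

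\medskip
\noindent\emph{Step 4: Size of the discontinuity set.}
By (B1), \eqref{annulus}, and \eqref{tube}, there is a union $\Sigma$ of $n$ segments, lying on the coordinate axes, such that all blocks of level at least $K$ vanish outside $\Sigma+B_{C\theta^K}$. Only finitely many blocks have level less than $K$. Hence $w_v$ is polyhedral near every point outside $\Sigma$, and $S(w_v)$ is contained in the union of $\Sigma+B_{C\theta^K}$ and of the sets $S(\beta)$, where $\beta$ ranges over the blocks of level less than $K$.

If $\beta$ has level $k$, then $S(\beta)$ is covered by at most $C$ simplices of dimension $n-1$ and diameter at most $C\lambda^k$. Consequently
\[
|S(\beta)+B_\delta|\leq C\delta\,(\lambda^{k(n-1)}+\delta^{n-1}).
\]
For $\delta\in(0,1)$ and $K\geq1$, (B3) and \eqref{summable} then give
\begin{align}
|S(w_v)+B_\delta|&\leq C(\theta^K+\delta)^{n-1}+C\delta\sum_{k<K}(N\lambda^{-1/2})^k\big(\lambda^{k(n-1)}+\delta^{n-1}\big)\notag\\
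&\leq C\theta^{K(n-1)}+C\delta+C\delta\,(N\lambda^{-1/2})^{K-1}\delta^{n-1}.\label{mink}
\end{align}
Choose $K\geq1$ such that $\theta^{K(n-1)}\leq\delta<\theta^{(K-1)(n-1)}$. Since $\theta^{n-1}=N\lambda^{n-1}$, by \eqref{count} we get
\[
(N\lambda^{-1/2})^{K-1}\delta^{n-1}\leq\big(N^n\lambda^{(n-1)^2-\frac12}\big)^{K-1}=\big(N^n\lambda^{n(n-2)+\frac12}\big)^{K-1}\leq1 .
\]
The right-hand side of \eqref{mink} is therefore at most $C\delta$, and $w_v$ is admissible.
\end{proof}

We can now classify polytopes up to dissections of finite area.

\begin{theorem}\label{t:main}
Let $P,Q\subset\R^n$ be polytopes with $|P|=|Q|$.
\begin{itemize}
\item[(1)] The following conditions are equivalent:
\begin{itemize}
\item[(i)] $P$ and $Q$ are equidecomposable by translations with admissible pieces;
\item[(ii)] $P$ and $Q$ are equidecomposable by translations with pieces of finite perimeter;
\item[(iii)] $h_\nu(P)=h_\nu(Q)$ for every $\nu\in\Sn$.
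\end{itemize}
\item[(2)] Let $G$ be either the group of maps $x\mapsto\pm x+a$ or the group of orientation-preserving isometries. Then $P$ and $Q$ are $G$-equidecomposable with admissible pieces.
\end{itemize}
In particular, a regular tetrahedron can be cut into finitely many open pieces, by cuts of finite total area, and reassembled into a cube.
\end{theorem}

\begin{proof}
Set $f:=\chi_P-\chi_Q$.

\medskip
\noindent\emph{Step 1: Translations.}
Admissible sets have finite perimeter, so (i) implies (ii). For $u\in BV(\R^n)$, with distributional derivative $Du$, set
\[
h_\nu(u):=-\sum_{s\in\R}\big\langle Du(\{x\colon\langle x,\nu\rangle=s\}),\nu\big\rangle .
\]
The sum converges absolutely, since $Du$ is a finite measure. It defines a linear, translation-invariant functional which agrees with \eqref{intro:h} on polytopes. Hence (ii) implies (iii). If (iii) holds, then $f$ satisfies \eqref{hyp}, and (i) follows from Proposition \ref{p:flow} and Lemma \ref{l:zylev}.

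\medskip
\noindent\emph{Step 2: Point reflections.}
Let $J(x):=-x$ and $f':=D_sf$, where $s^{n-1}=\frac12$. Then $h_\nu(f')=\frac12h_\nu(f)$ and $h_\nu(Jf')=-\frac12h_\nu(f)$. Thus $f-(f'-Jf')$ satisfies \eqref{hyp}, and Proposition \ref{p:flow} gives
\begin{equation}\label{final}
f=(f'-Jf')+\sum_{v\in\VV}(w_v-\tau_vw_v),
\end{equation}
with $w_v$ admissible. Lemma \ref{l:zylev} yields (2) for the first group, and also for the second one if $n$ is even.

\medskip
\noindent\emph{Step 3: Proper motions in odd dimensions.}
We use a classical observation of Gerling (cf.\ \cite{Dup}). Consider a simplex with facets $F_j$, whose inscribed sphere has centre $o$ and touches $F_j$ at $o_j$. The simplex is partitioned into the polytopes
\[
\operatorname{conv}\big(\{o,o_j\}\cup(F_j\cap F_l)\big)\cup\operatorname{conv}\big(\{o,o_l\}\cup(F_j\cap F_l)\big),\qquad j<l,
\]
each of which is symmetric in the hyperplane through $o$ and $F_j\cap F_l$. Hence $f'$ is an integer combination of functions $\chi_E$, where $E$ is a polytope invariant under a hyperplane reflection $r_E$. For $n$ odd $Jr_E$ preserves orientation, and $\chi_E-J\chi_E=\chi_E-Jr_E\chi_E$. So \eqref{final} is of the form \eqref{cobd} with orientation-preserving isometries, and Lemma \ref{l:zylev} applies.
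\end{proof}

\begin{remark}[Convex polytopes]
{\rm By Minkowski's uniqueness theorem, $h_\nu(P)=0$ for every $\nu$ if and only if the convex polytope $P$ is centrally symmetric. These are therefore exactly the convex polytopes which can be turned into a cube by translations and cuts of finite area. The regular octahedron is an example, although its Dehn invariant is not zero.}
\end{remark}

\begin{remark}[The ball]\label{r:ball}
{\rm The idea of Dubins, Hirsch, and Karush \cite{DHK} shows that a ball of radius $R$ is not equidecomposable with a polytope with pieces of finite perimeter. Indeed, for $u\in BV(\R^n)$ consider
\[
\sum_{a\in\R^n}\int_{\{|x-a|=R\}}\langle x-a,dDu(x)\rangle .
\]
Distinct spheres meet in $\Hs^{n-1}$-null sets, which are $|Du|$-null, so the sum converges absolutely. It is linear in $u$ and invariant under isometries. It vanishes on polytopes but not on the ball.}
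\end{remark}

\begin{remark}[Boundaries must be discarded]
{\rm As in Hilbert's problem, and unlike in \cite{MNP}, our partitions disregard the boundaries of the pieces. This cannot be avoided. If $E$ is a bounded Borel set with $\Hs^{n-1}(\partial E)<+\infty$, its Lebesgue density $\Theta_E$ exists $\Hs^{n-1}$-a.e.\ \cite[Theorem 3.61]{AFP}. The quantity $\int(\chi_E-\Theta_E)\,d\Hs^{n-1}$ is invariant under isometries and additive on exact partitions, and for a closed polytope it equals half the surface area. It thus distinguishes a regular tetrahedron from a cube of the same volume.}
\end{remark}

\section{Isolated singularities and semialgebraic pieces}\label{s:sharp}

We now prove that Theorem \ref{t:main} fails for two more regular classes of pieces. In both cases we replace the pieces by elements of $\PP$, additively and compatibly with isometries, and then apply Lemma \ref{l:zylev}. In this section $G$ is any group of isometries containing the translations.

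\subsection{The case of isolated singularities}
The segments in Definition \ref{d:adm} cannot be replaced by points.

\begin{theorem}\label{t:points}
Assume that two polytopes $P,Q\subset\R^n$ are $G$-equidecomposable with pieces whose characteristic functions are polyhedral near every point outside a finite set. Then they are $G$-equidecomposable with polytopal pieces.
\end{theorem}

\begin{proof}
For $z\in\R^n$ let $\PP_z$ be the group of compactly supported functions which are polyhedral near every point other than $z$.

\medskip
\noindent\emph{Step 1: Decomposition into orthoschemes.}
We construct homomorphisms $T_{z,\delta}\colon\PP_z\to\PP$, for $\delta>0$, such that
\begin{align}
T_{gz,\delta}(gf)&=g\,T_{z,\delta}f&&\text{for every isometry }g,\label{Teq}\\
T_{z,\delta}f&=f&&\text{if }f\in\PP\text{ and }\delta\text{ is small, depending on $f$ and $z$}.\label{Tid}
\end{align}
Let $V$ be a chain of affine subspaces $\{x\}=V_0\subset\dots\subset V_n=\R^n$, with $\dim V_j=j$. Choose an orthonormal basis $(u_j)$ such that $V_j=x+\operatorname{span}\{u_1,\dots,u_j\}$. If $f$ is polyhedral near $x$, we take the representative which near $x$ is locally constant outside finitely many hyperplanes, and set
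\[
m(f,V):=\sum_{\varepsilon\in\{\pm1\}^n}\varepsilon_1\cdots\varepsilon_n\lim_{s\to0^+}f\Big(x+\sum_{j=1}^n\varepsilon_js^ju_j\Big).
\]
The limits exist because the curves involved meet each hyperplane in finitely many points. Let $p_j$ be the orthogonal projection of $z$ onto $V_j$, and set
\[
O_z(V):=\operatorname{sgn}\Big(\prod_{j=1}^n\langle p_j-x,u_j\rangle\Big)\chi_{\operatorname{conv}\{p_0,\dots,p_n\}}.
\]
The basis is unique up to signs, and the product $m(f,V)O_z(V)$ does not depend on them.

Let $K$ be a convex polytope. If no facet of $K$ lies in $V_{n-1}$, the limits in $m(\chi_K,V)$ do not depend on $\varepsilon_n$, and the sum vanishes. Otherwise only one value of $\varepsilon_n$ contributes, and we are left with the analogous sum for that facet. By induction, $m(\chi_K,V)=0$ unless each $V_j$ is the affine hull of a face $F_j$ of $K$. In that case $m(\chi_K,V)=\varepsilon_1\cdots\varepsilon_n$, where $\varepsilon_ju_j$ points from $F_{j-1}$ into $F_j$.

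Now, a convex polytope is the signed sum of the cones over its facets from any point of its affine hull, with positive sign when the point and the polytope lie on the same side of the facet. Applying this to all faces, with the projections of $z$ as apexes, and using linearity, we obtain
\begin{equation}\label{ortho}
f=\sum_Vm(f,V)\,O_z(V)\qquad\text{for every }f\in\PP,
\end{equation}
with finitely many nonzero coefficients. For $f\in\PP_z$ we define
\[
T_{z,\delta}f:=\sum_{V\colon\operatorname{dist}(z,V_0)\geq\delta}m(f,V)\,O_z(V).
\]
This sum is finite by compactness, and \eqref{Teq} is clear. If $V_0=\{z\}$, then $O_z(V)=0$. Hence \eqref{Tid} follows from \eqref{ortho}.

\medskip
\noindent\emph{Step 2: Conclusion.}
After cutting the pieces $E_j$ along a fine grid, we may assume that $\chi_{E_j}\in\PP_{z_j}$ for some points $z_j$. Then $\chi_P-\chi_Q$ is the finite sum over $z$ of the functions
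\[
\psi_z:=\sum_{j\colon z_j=z}\chi_{E_j}-\sum_{j\colon g_jz_j=z}g_j\chi_{E_j}\in\PP_z .
\]
Since $\chi_P-\chi_Q$ and all $\psi_{z'}$ with $z'\neq z$ are polyhedral near $z$, so is $\psi_z$. Thus $\psi_z\in\PP$. For $\delta$ small, \eqref{Tid} and \eqref{Teq} give
\[
\chi_P-\chi_Q=\sum_zT_{z,\delta}\psi_z=\sum_j\big(T_{z_j,\delta}\chi_{E_j}-g_jT_{z_j,\delta}\chi_{E_j}\big),
\]
and we conclude by Lemma \ref{l:zylev}.
\end{proof}

\subsection{The case of semialgebraic pieces}
Cuts along algebraic surfaces do not remove Dehn's obstruction either. The proof uses chain complexes, in the spirit of \cite{Dup}; for the standard facts on semialgebraic sets see \cite{BCR}.

\begin{theorem}\label{t:semi}
If two polytopes $P,Q\subset\R^3$ are $G$-equidecomposable with semialgebraic pieces, then they are $G$-equidecomposable with polytopal pieces.
\end{theorem}

\begin{proof}
Let $\mathcal S_k$ be the group of finite integer combinations of bounded, oriented, $k$-dimensional semialgebraic cells in $\R^3$, regarded as currents, and let $\PP_k\subset\mathcal S_k$ be the subgroup of polyhedral chains. By the triangulation theorem, $\partial\mathcal S_k\subset\mathcal S_{k-1}$. We construct homomorphisms $r_k\colon\mathcal S_k\to\PP_k$ which are the identity on $\PP_k$ and commute with $\partial$ and with all isometries. Once this is done, applying $r_3$ to the identity $\chi_P-\chi_Q=\sum_j(\chi_{E_j}-g_j\chi_{E_j})$ gives \eqref{cobd} with $w_j\in\PP$, and Lemma \ref{l:zylev} concludes the proof.

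Every $c\in\mathcal S_k$ is uniquely a finite sum of chains $c_V$ supported on distinct irreducible real algebraic sets $V$ of dimension $k$. It thus suffices to define $r_k$ on chains supported on one such $V$. Note that if $c$ is supported on $V$ and $(\partial c)_W\neq0$, then $W\subset V$.

\medskip
\noindent\emph{Step 1: Centres and axes.}
Let $V$ be an irreducible curve or surface which is not a line or a plane. The set $Y_V:=\{a\colon V+a=V\}$ is an algebraic subgroup of $\R^3$, hence a linear subspace. By irreducibility, $Y_V=\{0\}$ if $V$ is a curve, and $\dim Y_V\leq1$ if $V$ is a surface.

The isometries of $Y_V^\perp$ which preserve $V\cap Y_V^\perp$ form a real algebraic group containing no nontrivial translation. An algebraic group contains the unipotent part of each of its elements, and the unipotent part of an isometry without fixed points is a nontrivial translation. So every element of this group has a fixed point, and the group has no closed subgroup isomorphic to $\R$. Being a Lie group with finitely many components, it is compact, and therefore has a common fixed point.

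It follows that some translate $A_V$ of $Y_V$ is invariant under all isometries of $\R^3$ which preserve $V$. If $V$ is a curve, we write $A_V=\{o_V\}$; after an orthogonal projection we may assume that $o_V$ lies in the affine hull of $V$. Making these choices for one set in each congruence class, we can arrange that $A_{gV}=gA_V$ for every isometry $g$.

\medskip
\noindent\emph{Step 2: The maps $r_0$ and $r_1$.}
We let $r_0$ be the identity, and $r_1c:=c$ if $c$ is supported on a line. If $c$ is supported on another irreducible curve $W$, we set
\[
r_1c:=\sum_a(\partial c)(a)\,[o_W,a],
\]
where $(\partial c)(a)$ is the coefficient of the point $a$ in $\partial c$. These coefficients add up to zero, so $\partial r_1c=\partial c$.

\medskip
\noindent\emph{Step 3: The maps $r_2$ and $r_3$.}
Let $c\in\mathcal S_2$ be supported on an irreducible surface $V$, and consider the polyhedral cycle $c':=r_1\partial c$. If $V$ is a plane, then $c'$ is supported in $V$, and we let $r_2c$ be the unique polyhedral chain in $V$ with boundary $c'$. If $V$ is not a plane and $A_V$ is a point, we let $r_2c$ be the cone over $c'$ from that point.

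In the remaining case $A_V$ is a line. Let $\pi$ be the orthogonal projection onto it, and for two points $a,b$ set $K(a,b):=[a,b,\pi b]-[a,\pi a,\pi b]$, degenerate triangles being zero. Then
\begin{equation}\label{prism}
\partial K(a,b)=[a,b]-[\pi a,\pi b]+[b,\pi b]-[a,\pi a].
\end{equation}
A line $W\subset V$ is parallel to $A_V$, since otherwise $V$ would contain a plane. For $a,b\in W$ the chain $K(a,b)$ is then an oriented rectangle, so $[a,b]\mapsto K(a,b)$ defines a homomorphism $K_W$ on the $1$-chains supported in $W$. For a $1$-chain $e$ supported on any other irreducible curve $W\subset V$ we set $K_We:=\sum_a(\partial e)(a)K(o_W,a)$. In both cases \eqref{prism} gives
\[
\partial K_We=r_1e-\pi_\#r_1e+\sum_a(\partial e)(a)\,[a,\pi a].
\]
We define $r_2c:=\sum_WK_W(\partial c)_W$. Since $\partial\partial c=0$, we get $\partial r_2c=c'-\pi_\#c'=c'$, because a compactly supported $1$-cycle in a line is zero.

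Finally, for $c\in\mathcal S_3$ we let $r_3c$ be the unique polyhedral $3$-chain whose boundary is the cycle $r_2\partial c$. By construction, all the maps $r_k$ are additive, commute with isometries, and fix polyhedral chains.
\end{proof}

\appendix
\section{Proof of the cancellation lemma}\label{a:zylev}

\begin{proof}[Proof of Lemma \ref{l:zylev}]
All sets below belong to the class under consideration, that is, they are admissible sets in the first case, and polytopes or the empty set in the second. Each class is closed under unions, intersections, and differences, up to null sets. We write $A\sim B$ for $G$-equidecomposability within the class. This is an equivalence relation, compatible with disjoint unions.

Split each $w_j$ into characteristic functions, and note that $-(\chi_E-g\chi_E)=\chi_{gE}-g^{-1}\chi_{gE}$. We may thus assume that
\[
\chi_P+\sum_j\chi_{g_jE_j}=\chi_Q+\sum_j\chi_{E_j}.
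\]
Let $X$ be a union of translates of the $E_j$ which are disjoint from one another and from $P\cup Q$. Each atom of the finite algebra generated by $P$, $Q$, $E_j$, and $g_jE_j$ is contained in as many sets on the left-hand side as on the right-hand side. Hence $P\cup X\sim Q\cup X$.

Cut $X$ along a grid into sets of measure less than $|P|/2$. Removing these one at a time, we see that it suffices to prove the following claim: if $X$ is disjoint from $A\cup B$, $2|X|<|A|$, and $A\cup X\sim B\cup X$, then $A\sim B$.

Let $\phi\colon A\cup X\to B\cup X$ be the piecewise isometry given by the equidecomposition, and set
\[
A_0:=A\cap\phi^{-1}(B),\qquad Z:=A\cap\phi^{-1}(X),\qquad Y:=X\cap\phi^{-1}(X),\qquad Z':=B\cap\phi(X).
\]
Then we have the disjoint unions
\[
A=A_0\cup Z,\qquad B=\phi(A_0)\cup Z',\qquad X=\phi(Z)\cup\phi(Y),\qquad\phi(X)=Z'\cup\phi(Y).
\]
In particular, $Z\cup Y\sim X\sim Z'\cup Y$. Moreover $|A_0|\geq|A|-|X|>|X|\geq|Y|$. Since $A_0$ and $Y$ are Jordan measurable, a fine enough grid has more cells inside $A_0$ than cells meeting $Y$. Therefore $Y\sim Y'$ for some $Y'\subset A_0$, and
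\[
A=Z\cup Y'\cup(A_0\setminus Y')\sim X\cup(A_0\setminus Y')\sim Z'\cup\phi(Y')\cup\phi(A_0\setminus Y')=B.\qedhere
\]
\end{proof}

\end{document}
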